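\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\MR}{\mathrm{MR}}
\newcommand{\Sym}{\mathrm{Sym}}

\title{Unique vs Findable: Hardness of Tensor Decomposition\\ at nearly Linear Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A generic $n\times n\times n$ tensor has a unique decomposition up to rank of order $n^2$, but the polynomial-time algorithms for generic components stop at rank $2n$. We show that they are optimal among algebraic algorithms up to a nearly logarithmic factor, assuming the hardness of the random MinRank problem. The proof is a recursive construction of tensors of nearly linear rank, over a finite field, that cannot be distinguished from uniformly random tensors. The construction has two further consequences, which hold for all efficient algorithms: tensor rank over a finite field cannot be approximated within $n^{1-o(1)}$, and no efficiently checkable criterion certifies that a random tensor has more than nearly linear rank. For every even order $d$, a ring variant of Learning Parity with Noise places the algebraic limit at rank $n^{d/2+o(1)}$, matching the known methods for underdetermined ICA.
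\end{abstract}

\section{Introduction}

Many algorithms for unsupervised learning estimate a moment tensor and then write it as a short sum of rank-one terms \cite{AGHKT}. Independent Component Analysis (ICA) is the standard example. One observes $x=As$, where $A\in\R^{n\times r}$ has unknown columns $a_1,\dots,a_r$ and the sources $s_1,\dots,s_r$ are independent. The $d$-th cumulant tensor of $x$ is
\[
T=\sum_{i=1}^r \mathrm{cum}_d(s_i)\,a_i^{\otimes d},
\]
so a decomposition of $T$ reveals the columns. The price is the number of samples needed to estimate $T$, which grows quickly with $d$. Vempala and Xiao \cite{VX} asked how far this price can be lowered when $r=n$, and proposed a recursive decomposition for the purpose. When there are more sources than dimensions, an earlier question is which order $d$ has to be used at all.

Identifiability asks for little. With generic components, the decomposition is unique up to rank $\Omega(n^{d-1})$ \cite{CO,COV}. The algorithms for generic components reach only $O(n^{\lfloor d/2\rfloor})$. For $d=3$ this is a gap between linear and quadratic rank, and narrowing it is one of the main open problems about tensor methods \cite{BCMV,BCMVopen,KMW}.

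Our main result is that the gap cannot be narrowed by more than a nearly logarithmic factor using algebraic algorithms, unless a well-studied cryptographic problem is much easier than it is believed to be. As far as we know, every published algorithm with a guarantee for generic components is algebraic in our sense.

\subsection{Related work}

For $r=n$, Auddy and Yuan \cite{AY} give an efficient ICA estimator that uses about $n^2$ samples, together with low-degree evidence that fewer do not suffice. This is at odds with the nearly linear bound stated in \cite{VX}. We rely on neither result.

At order three, simultaneous diagonalization handles generic rank $n$ \cite{LRA}. Koiran \cite{Koiran} reached $4n/3$, and Kothari, Moitra and Wein \cite{KMW} reached $(2-\eps)n$. Higher orders allow more components \cite{GVX,BCMV}. At even order $d$, rank $\Omega(n^{d/2})$ is achievable \cite{FOOBI,BCPV,JLV}. For \emph{Gaussian} components, numerical methods go up to $n^{3/2}/\mathrm{polylog}(n)$ at order three \cite{MSS}, and Wein \cite{Wein} gives low-degree evidence that this exponent is right.

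The closest work to ours is \cite{KMW}. It proves that a class of constant-degree flattenings cannot pass rank $O(n)$, and suggests that generic components are harder than Gaussian ones. It also stresses the connection with lower bounds on tensor rank. The lower bounds for explicit $n\times n\times n$ tensors are about $3n$ \cite{AFT}, and linear flattenings cannot prove more than $O(n)$ \cite{EGOW}. These barriers concern particular constructions. Ours is conditional, but it covers every efficient test, in the sense of natural proofs \cite{RR} and their algebraic analogue \cite{FSV,GKSS}. Equations of polynomial degree for low-rank tensors do exist \cite{KV}, so the obstacle lies in computing them. Tensor rank is NP-hard \cite{Hastad}, but the hardness of approximation results that we know give factors only slightly above $1$ \cite{Swernofsky,BIJL}.

Two ideas are borrowed. The trapdoored matrices of Vaikuntanathan and Zamir \cite{VZ} and of Braverman and Newman \cite{BN} replace a random matrix, recursively, by a smaller random object plus sparse noise. Our recursion follows this pattern, with slices in place of rows and low-rank noise in place of sparse noise. Our construction for higher orders follows the iterated products of Banerjee, Peikert and Rosen \cite{BPR}.

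\subsection{Our technique and results}

Consider appending one slice to a three-way array. A linear combination of the existing slices does not raise the tensor rank at all, and a matrix of rank $\rho$ raises it by at most $\rho$. Either kind of slice is easy to recognize. Their sum is not: recognizing it is the MinRank problem. So a random tensor can be enlarged by one apparently random slice at a cost of $\rho$ in rank, and $3n$ such steps build a whole $n\times n\times n$ tensor.

Let $\MR(m,\rho)$ be the distribution of
\[
\Big(M_1,\dots,M_{m-1},\ \sum_{i=1}^{m-1}s_iM_i+XY^T\Big),
\]
where $M_i\in\F_p^{m\times m}$, $s\in\F_p^{m-1}$ and $X,Y\in\F_p^{m\times\rho}$ are independent and uniform. A family of distributions, indexed by a size $m$ and a prime $p$, is \emph{pseudorandom} if the following holds for every constant $c$. For all large $m$ and all primes $p\le 2^{m^c}$, no Boolean circuit of size $m^c$ distinguishes it from uniform with advantage $m^{-c}$.

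\medskip
\noindent{\bf Assumption MinRank$(\rho)$.} Here $\rho=\rho(m)\le m$ is a nondecreasing function. The family $\MR(m,\rho(m))$ is pseudorandom.
\medskip

MinRank is used as a basis for post-quantum cryptography \cite{Courtois,CMV}. The regime above, with about $m$ matrices of size $m\times m$ and a small target rank, has been studied since the work of Kipnis and Shamir \cite{KS}. The best attacks we know \cite{GC,Bardet} take time exponential in $\rho$. The assumption is consistent with them for every $\rho=\omega(\log m)$. A more cautious reader can take $\rho=m^\delta$ for a small $\delta>0$.

Our main theorem concerns \emph{algebraic algorithms}. These use exact real arithmetic, comparisons and random numbers, followed by one diagonalization (Definition~\ref{def:alg}).

\begin{theorem}\label{thm:main}
Assume MinRank$(\rho)$. No algebraic algorithm of polynomial cost decomposes generic real tensors of order $3$ and rank $4\rho(n)\,n$, or of order $4$ and rank $4\rho(n)\,n^2$. The same holds for symmetric tensors, with ranks $16\rho(n)\,n$ and $32\rho(n)\,n^2$.
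\end{theorem}

With $\rho=\omega(\log m)$, the limit at order three therefore lies between $(2-\eps)n$ and any function that grows faster than $n\log n$. Over a finite field we obtain statements about arbitrary algorithms.

\begin{theorem}\label{thm:finite}
Fix a prime $p$, assume MinRank$(\rho)$ for this prime only, and let $r=4\rho(n)\,n$. There is an efficiently samplable pseudorandom distribution on $n\times n\times n$ tensors over $\F_p$ of rank at most $r$. Consequently, no family of polynomial-size circuits does any of the following.
\begin{enumerate}
\item[(a)] Distinguish tensors of rank at most $r$ from tensors of rank more than $n^2/4$.
\item[(b)] Given any tensor of rank at most $r$, find a decomposition with at most $n^2/4$ terms.
\item[(c)] Accept a $1/\poly(n)$ fraction of all tensors, while accepting only tensors of rank more than $r$.
\end{enumerate}
\end{theorem}

Part (a) rules out approximating tensor rank within $n/(16\rho)$. A factor $n$ is trivial: if the three flattenings have ranks $a\le b\le c$, then the tensor rank lies between $c$ and $ab\le nc$. Part (c) is a natural proofs barrier for tensor rank. For $p=2$ the search version of MinRank is enough (Claim~\ref{claim:search} in the appendix).

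A polynomial gap also follows from Learning Parity with Noise (LPN), and its ring variant handles all orders. Both assumptions are stated in Section~\ref{sec:lpn}.

\begin{theorem}\label{thm:lpn}
\begin{enumerate}
\item[(a)] Assume LPN. The order-three statements of Theorem~\ref{thm:main}, and parts (a) and (b) of Theorem~\ref{thm:finite}, hold with rank $n^{1.85}$.
\item[(b)] Assume Ring-LPN, and fix $d\ge3$ and $\eps>0$. No algebraic algorithm of polynomial cost decomposes generic real tensors, or generic real symmetric tensors, of order $d$ and rank $n^{d/2+\eps}$.
\end{enumerate}
\end{theorem}

The exponent in (b) is optimal for every even $d$. ICA algorithms often use several tensors with the same components, such as cumulants of different orders, or derivatives of the second characteristic function at two points \cite{GVX}. A constant number of them does not help.

\begin{corollary}\label{cor:ica}
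Fix $q$ and orders $d=d_1\ge d_2\ge\dots\ge d_q\ge1$. Suppose that an algebraic algorithm receives the tensors $T_j=\sum_{i=1}^r w_{ij}\,a_i^{\otimes d_j}$ for $j\le q$, with generic $a_i$ and $w_{ij}$, and must decompose $T_1$. The bounds for symmetric tensors in Theorems~\ref{thm:main} and~\ref{thm:lpn} still hold, with the rank multiplied by $q$.
\end{corollary}

All of these results are conditional, although the reductions behind them are not. Over the reals they do not cover iterative methods that only converge to a decomposition. Some such exception is necessary, since those methods succeed on Gaussian components at higher rank \cite{MSS}.

\section{Outline of approach}

The tensors we construct live over a finite field, and their components are far from generic. Neither fact protects an algebraic algorithm. If it succeeds on a set of real inputs of positive measure, then its correctness is a polynomial identity with integer coefficients. The identity remains true for special components, and it remains true modulo a prime. It fails for most tensors, which have no short decomposition. Testing the identity therefore distinguishes low-rank tensors from uniform ones.

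\subsection{Algebraic algorithms}

The order $d$ is a constant throughout. A tensor of rank at most $r$ is a sum $\sum_{i=1}^r a_{i1}\otimes\dots\otimes a_{id}$. In the symmetric case the input is $\sum_{i=1}^r w_i\,a_i^{\otimes d}$. We write $\theta$ for the list of all coordinates of the components and weights.

\begin{definition}\label{def:alg}
An \emph{algebraic algorithm of cost $S$} is a computation tree over $\R$. It starts from the input entries, the constant $1$, and a vector $u$ of at most $S$ auxiliary real numbers. Each path performs at most $S$ operations $+,-,\times,\div$ and sign tests. It outputs the coefficients of a monic polynomial $g(z)$ of degree $R<n^{d-1}/(d\cdot d!)$, and of vector-valued polynomials $v_1(z),\dots,v_d(z)$ of degree less than $R$. It \emph{succeeds} on $T$ if it never divides by zero and
\begin{equation}\label{eq:output}
T=\sum_{z\in\C:\ g(z)=0}v_1(z)\otimes\dots\otimes v_d(z),
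\end{equation}
where roots are counted with multiplicity. It \emph{decomposes generic tensors of rank $r$} if it succeeds for a set of pairs $(\theta,u)$ of positive Lebesgue measure.
\end{definition}

The vector $u$ supplies random choices, such as Gaussian contraction vectors. Kernels, ranges, intersections of subspaces and pseudoinverses are all computable in this model.

The form \eqref{eq:output} accounts for the final diagonalization. Suppose that a method forms a matrix with distinct eigenvalues and obtains one component from each eigenvalue by rational operations. Then $g$ is the characteristic polynomial, and those operations can be carried out once, modulo $g$. A factor that is found afterwards by solving a linear system is also covered, because \eqref{eq:output} is linear in the coefficients of $v_d$.

The definition asks for much less than the usual guarantee. Success on a set of positive measure is enough, and the output may have far more than $r$ terms.

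\subsection{Parity with noise}\label{sec:lpn}

The following two assumptions are used only for Theorem~\ref{thm:lpn}. In both, $\delta\in(0,1)$ is an arbitrary constant and $N$ is an arbitrary polynomial in the size $k$.

\medskip
\noindent{\bf Assumption LPN.} Let $G\in\F_p^{N\times k}$ and $s\in\F_p^k$ be uniform. Let each entry of $e\in\F_p^N$ independently be uniform with probability $k^{-\delta}$, and zero otherwise. Then $(G,Gs+e)$ is pseudorandom.

\medskip
\noindent{\bf Assumption Ring-LPN.} Let $k\ne p$ be prime, $\mathcal R=\F_p[z]/(z^k-1)$ and $\lambda=\lceil k^\delta\rceil$. Let $\chi$ be the law of a sum of $\lambda$ monomials with independent uniform coefficients and exponents. Draw $a_1,\dots,a_N$ uniformly from $\mathcal R$, and draw $s,e_1,\dots,e_N$ from $\chi$. Then $(a_j,\,a_js+e_j)_{j\le N}$ is pseudorandom.
\medskip

The first is low-noise LPN over general prime fields \cite{Alekhnovich,JLS}. The second combines the many-sample ring problem of \cite{Lapin} with the sparse secrets and errors used in \cite{BCGIKS}, over the cyclic ring.

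We use two standard facts. Polynomially many independent samples from an efficiently samplable pseudorandom family are jointly pseudorandom. An efficiently computable surjective linear map preserves pseudorandomness. In all our reductions, any randomness that is independent of the challenge can be fixed by averaging.

\section{Recursive Extension}

The construction starts from a small uniform tensor and enlarges its three modes in turn. Taking turns keeps the number of slices comparable to their side length, which is the regime of the assumption.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\vspace{0.05in}
{\bf Recursive-Extend}$(m)$, with global parameters $n,\rho,p$
\begin{enumerate}
\item (Base) If $m\le\sqrt n$, return a uniform $m\times m\times m$ tensor over $\F_p$.
\item (Recurse) Set $T=$ Recursive-Extend$(m-1)$.
\item (Extend) For each mode $j=1,2,3$ in turn:
\begin{enumerate}
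\item Let $T_1,\dots,T_{m-1}\in\F_p^{b\times c}$ be the slices of $T$ along mode $j$. Here $b,c\in\{m-1,m\}$.
\item Draw fresh uniform $s\in\F_p^{m-1}$, $X\in\F_p^{b\times\rho}$ and $Y\in\F_p^{c\times\rho}$.
\item Append the slice $\sum_i s_iT_i+XY^T$ to $T$ along mode $j$.
\end{enumerate}
\item Return $T$.
\end{enumerate}
\vspace{0.02in}
\end{minipage}}
\end{center}

We call each execution of steps (a)--(c) an \emph{extension}. With $n_0=\lfloor\sqrt n\rfloor$, the call Recursive-Extend$(n)$ makes $L=3(n-n_0)$ extensions.

\section{Analysis}

There are three steps.
\begin{enumerate}
\item Recursive-Extend produces tensors of low rank, and any distinguisher for them solves MinRank.
\item LPN and Ring-LPN give pseudorandom tensors with the ranks in Theorem~\ref{thm:lpn}.
\item An algebraic decomposition algorithm over $\R$ gives a distinguisher over some $\F_p$.
\end{enumerate}

\subsection{Pseudorandom tensors of nearly linear rank}

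The next theorem uses no assumption.

\begin{theorem}\label{thm:hybrid}
Let $1\le\rho\le n$. The output of Recursive-Extend$(n)$ always has rank at most $(3\rho+1)n$. Suppose that a circuit of size $S$ distinguishes it from a uniform tensor with advantage $\eps$. Then for some $m$ with $\sqrt n<m\le n$, a circuit of size $S+\poly(n,\log p)$ distinguishes $\MR(m,\rho)$ from uniform with advantage at least $\eps/(3n)$.
\end{theorem}

\begin{proof}
The base tensor is the sum of its $n_0^2$ fibers, so its rank is at most $n$. Consider an extension along the first mode; the other modes are symmetric. Let $T=\sum_{l=1}^r a_l\otimes b_l\otimes c_l$ before the extension, and let $x_t,y_t$ be the columns of $X,Y$. The extended tensor is
\[
\sum_{l=1}^r\begin{pmatrix}a_l\\ \langle s,a_l\rangle\end{pmatrix}\otimes b_l\otimes c_l\;+\;\sum_{t=1}^{\rho}e_m\otimes x_t\otimes y_t,
\]
where $e_m$ is the last coordinate vector. So each extension adds at most $\rho$ to the rank, and the final rank is at most $n+L\rho\le(3\rho+1)n$.

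For $0\le t\le L$, define a distribution $H_t$ as follows. Draw a uniform tensor of the shape reached after $t$ extensions, and apply extensions $t+1,\dots,L$ to it. Then $H_0$ is the output distribution and $H_L$ is uniform. Hence for some $t$ the circuit distinguishes $H_{t-1}$ from $H_t$ with advantage at least $\eps/L$.

Say that extension $t$ appends the $m$-th slice along mode $j$, and that the slices have size $b\times c$. Given a challenge consisting of $m$ matrices of size $m\times m$, keep the top left $b\times c$ block of each. Stack these blocks along mode $j$, and apply extensions $t+1,\dots,L$ with fresh randomness. An extension uses only the entries of the current tensor, and not a decomposition of it, so this takes $\poly(n,\log p)$ gates.

If the challenge is uniform, the stack is uniform and the result has law $H_t$. Suppose instead that the challenge comes from $\MR(m,\rho)$. The first $m-1$ blocks form a uniform tensor of the shape reached after $t-1$ extensions. The last block is their combination with coefficients $s$, plus $X'Y'^T$, where $X'$ and $Y'$ are the first $b$ rows of $X$ and the first $c$ rows of $Y$. This is exactly extension $t$, so the result has law $H_{t-1}$.
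\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Run Recursive-Extend$(n)$ with $\rho=\rho(n)$. The rank is at most $r$. A polynomial-size distinguisher with inverse-polynomial advantage would give one for $\MR(m,\rho(n))$ with $\sqrt n<m\le n$. Adding $\rho(n)-\rho(m)$ independent terms $xy^T$ to the last matrix maps $\MR(m,\rho(m))$ to $\MR(m,\rho(n))$, and it preserves the uniform law. Since $n<m^2$, this contradicts MinRank$(\rho)$. The argument is uniform over primes of polynomial bit length, so under the full assumption the output is pseudorandom for all such primes.

At most $p^{3nR}$ tensors have rank at most $R$. So a uniform tensor has rank at most $n^2/4$ with probability at most $p^{-n^3/4}$. A circu for (a) or (c) is therefore a distinguisher. So is a circuit for (b), followed by a check of its output.
\end{proof}

\subsection{Pseudorandom tensors from parity with noise}

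Both constructions below are the sum of a sparse tensor and a restriction of a multiplication tensor. The first part has rank at most its number of nonzero entries. The second has low rank because multiplication has fast algorithms.

\begin{lemma}\label{lem:lpn}
Under LPN, there is a pseudorandom family of $n\times n\times n$ tensors that have rank at most $n^{1.849}$ with probability $1-o(1)$, uniformly in $p$.
\end{lemma}

\begin{proof}
Let $h=\lceil\sqrt n\rceil$, $k=\lceil n^{1.155}\rceil$ and $\delta=0.997$. For $i,j\le h^2$, draw uniform matrices $X_i\in\F_p^{h\times k}$ and $Y_j\in\F_p^{k\times h}$. Index the third mode by pairs $(a,b)\in[h]^2$, and set
\[
T_{i,j,(a,b)}=(X_iY_j)_{ab}+E_{i,j,(a,b)},
\]
where the entries of $E$ are independent LPN errors of rate $k^{-\delta}$.

Stack the $X_i$ vertically into a matrix $G$, and the $Y_j$ horizontally into a matrix $W$. The entries of $T$ are a rearrangement of the entries of $GW$ plus noise. The columns of this matrix are LPN instances with a common $G$ and independent secrets. Given $G$, a reduction can generate any of the columns itself. Replacing them by uniform columns one at a time shows that $T$ is pseudorandom.

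By \cite{CW}, multiplication of $h\times h$ matrices has rank $O(h^{2.38})$, uniformly over all fields. Splitting the inner dimension into blocks gives an identity $XY=\sum_{t\le R}\alpha_t(X)\beta_t(Y)Z_t$, with linear forms $\alpha_t,\beta_t$, fixed matrices $Z_t$, and
\[
R=O\big(\lceil k/h\rceil\,h^{2.38}\big)=O(n^{1.845}).
\]
Thus $T-E=\sum_t(\alpha_t(X_i))_i\otimes(\beta_t(Y_j))_j\otimes Z_t$ has rank at most $R$. The expected number of nonzero entries of $E$ is at most $h^6k^{-\delta}=O(n^{1.8485})$. Apply Markov's inequality, and keep an $n\times n\times n$ block of $T$.
\end{proof}

\begin{lemma}\label{lem:ring}
Fix $d\ge3$ and $\eps\in(0,1)$. Under Ring-LPN, there is a pseudorandom family of tensors in $(\F_p^n)^{\otimes d}$ that have rank at most $n^{d/2+\eps}$ with probability $1-o(1)$, uniformly in $p$.
\end{lemma}

\begin{proof}
By Bertrand's postulate there is a prime $k\ne p$ between $n^{d/2}$ and $4n^{d/2}$. Take $\delta=\eps/d^2$, so that $\lambda^{d-2}=O(n^{\eps/2})$. All indices $i_t$ range over $[n]$. Draw independent uniform elements $v_{i_1}\in\mathcal R$. For $t=2,\dots,d-1$, set
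\[
v_{i_1\dots i_t}=v_{i_1\dots i_{t-1}}\,s_{t,i_t}+e_{i_1\dots i_t},
\]
where all the $s_{t,i}$ and $e_{i_1\dots i_t}$ are independent draws from $\chi$. Let $T_{i_1\dots i_d}$ be the coefficient of $z^{i_d-1}$ in $v_{i_1\dots i_{d-1}}$.

We show by induction that the elements at each level $t$ are jointly pseudorandom. Level $t$ is an efficient function of level $t-1$ and fresh randomness, so we may replace level $t-1$ by uniform elements. For each fixed $i_t$, the elements $v_{i_1\dots i_t}$ are then the second coordinates of $n^{t-1}$ Ring-LPN samples with secret $s_{t,i_t}$. The $n$ secrets are independent, so these $n$ groups can be replaced by uniform elements one at a time. It follows that $T$ is pseudorandom.

Unrolling the recursion gives
\begin{equation}\label{eq:unroll}
v_{i_1\dots i_{d-1}}=v_{i_1}\prod_{t=2}^{d-1}s_{t,i_t}\;+\;\sum_{t=2}^{d-1}e_{i_1\dots i_t}\prod_{t'=t+1}^{d-1}s_{t',i_{t'}}.
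\end{equation}
Write $T=T'+E$ accordingly. The sum in \eqref{eq:unroll} expands into at most $d\lambda^{d-2}$ monomials, and the exponent of each is uniform modulo $k$. So the expected number of nonzero entries of $E$ is at most
\[
n^{d-1}\cdot d\lambda^{d-2}\cdot\frac nk=O(n^{d/2+\eps/2}).
\]

To bound the rank of $T'$, represent ring elements by polynomials of degree less than $k$. Before reduction, the first product in \eqref{eq:unroll} has degree less than $dk$. Choose $dk$ distinct points $\zeta$ in an extension $K$ of $\F_p$ of degree $\ell=O(\log k)$. Interpolation, reduction modulo $z^k-1$ and extraction of a coefficient are linear. Hence there are constants $c_{\zeta,i}\in K$ with
\[
T'_{i_1\dots i_d}=\sum_\zeta v_{i_1}(\zeta)\,s_{2,i_2}(\zeta)\cdots s_{d-1,i_{d-1}}(\zeta)\,c_{\zeta,i_d}.
\]
This is a decomposition over $K$ with $dk$ terms. Expand the first $d-1$ factors of each term in a basis of $K$ over $\F_p$, and apply entrywise an $\F_p$-linear map $K\to\F_p$ that fixes $1$. The result is a decomposition of $T'$ over $\F_p$ with at most $dk\ell^{d-1}$ terms. Markov's inequality for $E$ completes the proof.
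\end{proof}

\subsection{From algorithms to distinguishers}

Let $V$ be the space of inputs. It consists of all tensors, of symmetric tensors, or of tuples of symmetric tensors as in Corollary~\ref{cor:ica}. A symmetric tensor is given by one coordinate for each multiset of indices. Let $\Phi(\theta)\in V$ be the input with $r$ components $\theta$. In every case $\Phi$ is a polynomial map with integer coefficients.

\begin{lemma}\label{lem:equation}
Suppose that an algebraic algorithm of cost $S$ succeeds on $\Phi(\theta)$ for a set of pairs $(\theta,u)$ of positive measure. Then there is a nonzero integer polynomial $P(y,u)$, where $y$ denotes the coordinates of $V$, such that $P(\Phi(\theta),u)$ is the zero polynomial. Moreover, $P$ is computed from its variables and the constant $1$ by $\poly(S,n)$ additions, subtractions and multiplications.
\end{lemma}

\begin{proof}
The tree has finitely many paths. Fix one that is followed, with success, on a set $\Omega$ of positive measure. Deleting its tests leaves a straight-line program in $(y,u)$. Each divisor in this program is nonzero at the points $(\Phi(\theta),u)$ with $(\theta,u)\in\Omega$. In particular it is a nonzero rational function, so the program defines rational functions of $(y,u)$ for unrestricted $y$.

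Let $T$ be the part of $y$ that is to be decomposed. Extend the program to compute the residual
\[
\Delta=T-\sum_{g(z)=0}v_1(z)\otimes\dots\otimes v_d(z).
\]
No roots are needed for this. If $C_g$ is the companion matrix of $g$, then entry $(i_1,\dots,i_d)$ of the sum is the trace of $v_{1,i_1}(C_g)\cdots v_{d,i_d}(C_g)$. Now remove the divisions by carrying a numerator and a denominator for each value, using the usual rules for fractions. All the denominators are nonzero at the points coming from $\Omega$.

We claim that some entry of $\Delta$ has a nonzero numerator. Suppose not. Fix $u$, and any input tensors other than $T$, to their values at one point of $\Omega$. Then every real $T$ outside a hypersurface has complex rank at most $R$. These tensors are Zariski dense in a space of dimension at least $n^d/d!$. On the other hand, the tensors of complex rank at most $R$ are the image of a polynomial map from $\C^{dnR}$, and $dnR<n^d/d!$. This is a contradiction.

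Let $P$ be such a numerator. The polynomial $P(\Phi(\theta),u)$ vanishes on $\Omega$, which has positive measure, so it is identically zero.
\end{proof}

The degree of $P$ may be exponential and its coefficients doubly exponential. A prime of polynomial bit length accommodates both.

\begin{lemma}\label{lem:prime}
Let $P$ be as in Lemma~\ref{lem:equation}, computed by at most $\sigma$ operations, where $\sigma$ is sufficiently large. There is a prime $p$ with $2^{\sigma+2}<p\le2^{3\sigma}$ and a randomized test of size $\poly(\sigma)$ with the following behavior. It accepts $\Phi(\theta)$ for every $\theta$ over $\F_p$, and it accepts a uniform input over $\F_p$ with probability at most $1/4$.
\end{lemma}

\begin{proof}
By induction on the number of operations, $P$ has degree at most $2^\sigma$, and the absolute values of its coefficients sum to at most $2^{2^\sigma}$. A fixed nonzero coefficient therefore has at most $2^\sigma$ prime divisors. By Chebyshev's estimate, the stated range contains more than $2^\sigma$ primes. Choose one that does not divide this coefficient, so that $P$ is nonzero modulo $p$.

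On input $y$, the test draws $u$ uniformly over $\F_p$ and accepts if $P(y,u)=0$. The identity $P(\Phi(\theta),u)=0$ holds over the integers, and hence over $\F_p$. For uniform $y$, the Schwartz--Zippel lemma bounds the acceptance probability by $2^\sigma/p\le1/4$.
\end{proof}

\begin{proposition}\label{prop:transfer}
Suppose that some efficiently samplable pseudorandom family of order-$d$ tensors has rank at most $r_0(n)$ with probability $1-o(1)$, uniformly in $p$. Then no algebraic algorithm of polynomial cost decomposes generic tensors of rank $r\ge r_0$. None solves the symmetric problem of Corollary~\ref{cor:ica} with $r\ge2^{d-1}q\,r_0$ components.
\end{proposition}

\begin{proof}
Given such an algorithm, apply Lemmas~\ref{lem:equation} and~\ref{lem:prime} with $\sigma=\poly(n)$, taking $\sigma\ge n$. We get a test of polynomial size over a prime $p>d$ of polynomial bit length. It suffices to exhibit a pseudorandom input that has the form $\Phi(\theta)$ with probability $1-o(1)$, since the test then has advantage $3/4-o(1)$. In the nonsymmetric case the given family will do, after padding with zero components.

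For the symmetric case, let $\Sym$ denote averaging over permutations of the modes. As $p>d$, this is a linear surjection onto the symmetric tensors, so it preserves pseudorandomness. The polarization identity
\[
\Sym(a_1\otimes\dots\otimes a_d)=\frac1{2^{d-1}d!}\sum_{\xi\in\{\pm1\}^d,\ \xi_1=1}\xi_1\cdots\xi_d\,\Big(\sum_j\xi_ja_j\Big)^{\otimes d}
\]
shows that it maps a tensor of rank at most $r_0$ to a weighted sum of at most $2^{d-1}r_0$ powers.

Now draw $q$ independent tensors from the family. In the $j$-th, fix $d-d_j$ of the indices, which does not increase the rank, and then symmetrize. The resulting tuple is pseudorandom. Take the union of the $q$ lists of components, and give each component weight zero in the tensors where it does not occur. With probability $1-o(1)$, this writes the tuple as $\Phi(\theta)$ with at most $2^{d-1}q\,r_0$ components.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:lpn} and Corollary~\ref{cor:ica}]
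Under MinRank$(\rho)$, the proof of Theorem~\ref{thm:finite} gives a pseudorandom family of order $3$ with $r_0=4\rho(n)\,n$. Stacking $n$ independent copies along a fourth mode gives a pseudorandom family of order $4$ with $r_0=4\rho(n)\,n^2$. Proposition~\ref{prop:transfer} with $q=1$ gives Theorem~\ref{thm:main}.

For Theorem~\ref{thm:lpn}, apply the proposition to Lemma~\ref{lem:lpn}, and to Lemma~\ref{lem:ring} with $\min(\eps,1)/2$ in place of $\eps$. The slack in the exponents absorbs the factor $2^{d-1}$. The counting argument for parts (a) and (b) of Theorem~\ref{thm:finite} needs low rank only with probability $1-o(1)$, so it applies to Lemma~\ref{lem:lpn} as well. Taking general $q$ gives Corollary~\ref{cor:ica}.
\end{proof}

\section{Conclusion}

Under the stated assumptions, the known algebraic methods already have the best exponent at order three and at every even order. Going substantially further requires tools outside exact algebra, such as the numerical methods that succeed on Gaussian components.

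Several questions remain. At order three there is a logarithmic gap between our bound and the rank $(2-\eps)n$ of \cite{KMW}. At odd orders $d\ge5$ the gap is a factor of about $\sqrt n$. Over a finite field, we have not shown hardness against arbitrary algorithms when the components are themselves uniform. Finally, it is open whether a numerical algorithm can decompose smoothed real tensors of rank $n^{1+\eps}$ when the perturbation is only inverse polynomial.

\section{Appendix}

Over $\F_2$, the decision form of MinRank follows from the search form. The argument is the one used for LPN in \cite{AIK}; see also \cite{CMV}.

\begin{claim}\label{claim:search}
Let $p=2$, and suppose that a circuit of size $S$ distinguishes $\MR(m,\rho)$ from uniform with advantage $\eps$. Then there is a circuit of size $\poly(S,m,1/\eps)$ that, given $(M_1,\dots,M_m)\sim\MR(m,\rho)$, finds with probability $\Omega(\eps)$ a vector $s'$ such that $M_m-\sum_{i<m}s'_iM_i$ has rank at most $\rho$.
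\end{claim}

\begin{proof}
We may assume that the circuit accepts $\MR(m,\rho)$ more often than uniform inputs. Given a uniform $w\in\F_2^{m-1}$, we predict $\langle w,s\rangle$ as follows. Draw a uniform matrix $B$ and a uniform bit $\beta$. Put $M_i'=M_i+w_iB$ for $i<m$, and $M_m'=M_m+\beta B$. Then
\[
M_m'=\sum_{i<m}s_iM_i'+XY^T+\big(\beta+\langle w,s\rangle\big)B.
\]
Given $(w,s,X,Y,\beta)$, the matrices $M_1',\dots,M_{m-1}',B$ are independent and uniform. So the new instance has law $\MR(m,\rho)$ if $\beta=\langle w,s\rangle$, and it is uniform otherwise. Output $\beta$ if the circuit accepts the new instance, and $1+\beta$ if it rejects. This prediction is correct with probability $(1+\eps)/2$.

By averaging, with probability at least $\eps/2$ over the instance and its secret, the prediction is correct with probability at least $1/2+\eps/4$. From such a predictor, the Goldreich--Levin algorithm \cite{GL} produces in time $\poly(m,1/\eps)$ a list that contains $s$ with constant probability. Each candidate is checked by one rank computation.
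\end{proof}

\end{document}
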